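\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\def\w{\omega}
\def\BC{\mathbb{C}}
\def\BQ{\mathbb{Q}}
\def\BZ{\mathbb{Z}}
\def\BM{\mathbb{M}}
\def\AA{\mathscr{A}}
\def\BB{\mathscr{B}}
\def\MM{\mathscr{M}}
\def\PP{\mathscr{P}}
\def\RR{\mathscr{R}}
\def\ee{\mathbf{e}}
\def\Mod{\text{-mod}}
\newcommand\ol[1]{\overline{#1}}
\newcommand\rev{\mathrm{rev}}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\rank{rank}

\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Prescribed automorphism groups]{Modular quasi-Hopf algebras and vertex operator algebras with prescribed automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every modular quasi-Hopf algebra $D^\w(G,A)$ of Mason and Ng comes from the \emph{full} automorphism group of a vertex operator algebra. In each sufficiently large admissible central charge there is a strongly rational $U$ with $\Aut(U)\cong G/A$ whose fixed-point subalgebra has module category $\Rep(D^\w(G,A))$. In particular every finite group, with any prescribed anomaly, is the automorphism group of a holomorphic vertex operator algebra. The trivial group gives holomorphic vertex operator algebras without automorphisms, so Kneser's theorem on neighbouring lattices has no analogue for cyclic orbifolds.
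\end{abstract}
\maketitle

\noindent Table of Contents\\
1.\ Introduction and statement of results.\\
2.\ Background and preliminary results.\\
3.\ Two constructions of finite groups.\\
4.\ The holomorphic case.\\
5.\ The general case.\\
6.\ Some consequences.

\section{Introduction and statement of results}

Let $G$ be a finite group and $\w$ a normalized $3$-cocycle on $G$. To an $\w$-admissible central subgroup $A$, with a choice of admissible pair, Mason and Ng \cite{MN1} attach a quotient $D^\w(G,A)$ of the twisted quantum double $D^\w(G)$ of \cite{DPR}. In \cite{MN2} they decide when it is modular for groups with one involution, and they pose the reconstruction problem. This asks for a vertex operator algebra (VOA) $U$ with an action of $\ol G=G/A$ such that $U^{\ol G}\Mod\simeq\Rep(D^\w(G,A))$. They propose explicit answers for the binary polyhedral groups and $2.J_2$, and single out $SL_2(q)$ as a case with no candidate.

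Such a $U$ is now known to exist. Evans and Gannon \cite{EG} treated the case $A=1$ and Gannon and Riesen \cite{GR} the general case, both assuming that finite orbifolds are strongly rational. That assumption was proved for solvable groups in \cite{CM}, for the icosahedral orbifold in \cite{Xu}, and in general by Riesen \cite{Ri}, building on McRae \cite{Mc2}.

These constructions present $\ol G$ as a subgroup of an automorphism group that they do not control, so the quasi-Hopf algebra depends on a choice of subgroup. The situation of the Moonshine module $V^\natural$ is quite different. There the Monster is the whole automorphism group, and the twisted double is an invariant of the VOA alone. Which groups and which quasi-Hopf algebras occur in this intrinsic way? We prove that all of the modular $D^\w(G,A)$ do.

Call a positive integer $c$ \emph{admissible} for a modular tensor category if $e^{2\pi ic/8}$ is its multiplicative central charge. For twisted doubles this means $8\mid c$.

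\begin{main}
Suppose that $D^\w(G,A)$ is modular. For every sufficiently large admissible $c$ there is a strongly rational VOA $U$ of central charge $c$ such that
\begin{enumerate}
\item[\rm(a)] $\Aut(U)\cong G/A$;
\item[\rm(b)] $U^{\Aut(U)}\Mod\simeq\Rep(D^\w(G,A))$ as modular tensor categories;
\item[\rm(c)] $U_1=0$, and $U$ has exactly $|A|$ simple modules, all of them invertible.
\end{enumerate}
\end{main}

For $A=1$ this says that \emph{every finite group is the automorphism group of a holomorphic VOA}, and that its anomaly in $H^3(G,\BC^\times)$ can be chosen freely. This is the analogue of Frucht's theorem on graphs \cite{Fr}.

Even the case $G=1$ appears to be new. Unimodular lattices with no isometries besides $\pm1$ are plentiful \cite{Ba}. But the usual constructions of holomorphic VOAs (from lattices, Virasoro frames or cyclic orbifolds) end with a simple current extension, and the dual of the grading group then acts by automorphisms. We obtain holomorphic VOAs with no automorphisms in every large central charge divisible by $8$. No chain of cyclic orbifolds joins them to any other VOA (Corollary \ref{c:rigid}).

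The proof has two stages. For $A=1$ we take the fixed points of a perfect group on a tensor power of $V^\natural$, and extend by twisted sectors. The group is built from a graph. It is cut out by conditions involving two blocks of tensor factors at a time, while each of its nonidentity elements moves at least three blocks. This allows the entire construction to be recovered from the resulting VOA. For general $A$ we glue such a VOA to a lattice orbifold that has no simple currents.

Several ingredients are borrowed. Realizing a cocycle by inflating it to a permutation group on which it becomes trivial is the method of \cite{EG} (see also \cite{WWW}); we need the kernel to be perfect. Gluing to a holomorphic orbifold is the reconstruction strategy of \cite{GR}. Lifting automorphisms of an orbifold through their action on its modules goes back to Shimakura \cite{Sh}. What is added here is the control of all automorphisms. Our central charges are very large, and we say nothing about the least possible one, or about modular quasi-Hopf algebras not of the form $D^\w(G,A)$.

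Section 2 collects the results that we quote, and Section 3 contains the group theory. The two stages occupy Sections 4 and 5. Section 6 treats groups with one involution, VOAs without automorphisms, and the super-modular case.

\section{Background and preliminary results}

\subsection{Orbifolds and extensions}
A VOA is \emph{strongly rational} if it is simple, self-dual, rational, $C_2$-cofinite and of CFT type. Then $V\Mod$ is a modular tensor category \cite{Hu}, and $V$ is \emph{holomorphic} if $V$ is its only simple module. We call a strongly rational $V$ \emph{positive} if every other simple module has positive lowest weight. In that case all categorical dimensions are positive \cite{DJX}. All modular categories below have positive dimensions, so braided equivalences between them are ribbon equivalences.

If $V_1=0$, then $V_2$ is a commutative algebra under $a\cdot b=a_1b$, whose identity is half the conformal vector. A nonzero $\ee\in V_2$ with $\ee\cdot\ee=2\ee$ is a \emph{Virasoro vector}. Two of them are \emph{orthogonal} if their product is zero.

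\begin{thm}\label{t:orb}
Let $V$ be strongly rational and let $G\subseteq\Aut(V)$ be finite.
\begin{enumerate}
\item[\rm(i)] {\rm(\cite{Ri}, \cite{Mc2})} $V^G$ is strongly rational.
\item[\rm(ii)] {\rm(\cite{DLM1}, \cite{HMT}, \cite{Mc1})} The simple $V^G$-submodules of $V$ span a fusion subcategory $\Rep(G)$ of $V^G\Mod$, in which $V$ is the algebra of functions $\BC^G$. The map $K\mapsto V^K$ is a bijection from subgroups of $G$ to subVOAs containing $V^G$, and $G$ is the pointwise stabilizer of $V^G$ in $\Aut(V)$.
\item[\rm(iii)] {\rm(\cite{Mc1})} $V^G\Mod$ is the $G$-equivariantization of the category of sums of $g$-twisted $V$-modules, $g\in G$. In particular, each simple $V^G$-module lies in a simple twisted module. The centralizer of $\Rep(G)$ is the equivariantization of $V\Mod$.
\item[\rm(iv)] {\rm(\cite{DLM2}, \cite{DNR})} If $V$ is holomorphic, there is a unique simple $g$-twisted module $V(g)$ for each $g\in G$. There is also a class $\alpha\in H^3(G,\BC^\times)$, the \emph{anomaly}, and an equivalence $V^G\Mod\simeq\Rep(D^\alpha(G))$ which is the identity on $\Rep(G)$. The simple objects outside $\Rep(G)$ are the simple summands of the $V(g)$ with $g\ne1$. The anomaly commutes with restriction to subgroups and is multiplicative on tensor products.
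\end{enumerate}
\end{thm}

We also use the theory of extensions (\cite{HKL}, \cite{CKM}; see \cite[\S2.2]{GR}). If $V$ is positive, the connected \'etale algebras in $V\Mod$ are the same thing as the positive VOAs containing $V$ with the same conformal vector. Algebra isomorphisms are the VOA isomorphisms that fix $V$ pointwise, and the module category of an extension is the category of local modules for the algebra. Recall that the connected \'etale algebras in $\Rep(G)$ are the $\BC^{G/K}$, and that $\BC^{G/K}$ determines $K$ up to conjugacy.

\begin{lem}\label{l:lift}
Let $V$ and $G$ be as in Theorem \ref{t:orb}, with $V^G$ positive. If $\phi\in\Aut(V^G)$ permutes a set of simple modules that generates $\Rep(G)$, then $\phi$ extends to an automorphism of $V$ normalizing $G$.
\end{lem}
\begin{proof}
Twisting by $\phi$ preserves fusion rules, so it preserves dimensions and the subcategory $\Rep(G)$. The embedding $V^G\xrightarrow{\phi}V^G\subseteq V$ therefore makes $V$ into a connected \'etale algebra of dimension $|G|$ in $\Rep(G)$. This algebra is isomorphic to $\BC^G$, and an isomorphism is an extension of $\phi$. It normalizes the pointwise stabilizer $G$ of $V^G$.
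\end{proof}

\subsection{Tensor powers of the Moonshine module}
The VOA $V^\natural$ is holomorphic of central charge $24$, has $V^\natural_1=0$, and is generated by $V^\natural_2$. Its automorphism group is the Monster $\BM$. The Griess algebra $V^\natural_2$ is simple, and its $\BM$-invariants are spanned by the conformal vector \cite{FLM}. For a finite nonempty set $X$ put $H_X=(V^\natural)^{\otimes X}$. The group $\BM\times\Sym(X)$ acts faithfully on $H_X$, with $\BM$ acting diagonally.

\begin{lem}\label{l:moon}
\begin{enumerate}
\item[\rm(i)] For $P\subseteq\Sym(X)$, the normalizer of $\BM\times P$ in $\Aut(H_X)$ is $\BM\times N_{\Sym(X)}(P)$.
\item[\rm(ii)] If $|\BM|$ divides $|X|$, the anomaly of $\BM\times\Sym(X)$ is trivial.
\item[\rm(iii)] Let $k=(g,\sigma)\ne1$. The lowest weight of $H_X(k)$ is at least $|X|/2$ if $\sigma=1$, and at least $3s/2$ if $\sigma$ has $s$ cycles of length greater than $1$. In particular it is positive.
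\end{enumerate}
\end{lem}
\begin{proof}
(i) The weight $2$ space generates $H_X$ and is a direct sum of copies of a simple algebra. Hence $\Aut(H_X)=\BM^X\rtimes\Sym(X)$. The normalizer of $\BM\times P$ normalizes its intersection with $\BM^X$, which is the diagonal. Since $Z(\BM)=1$, the normalizer of the diagonal is $\BM\times\Sym(X)$, and (i) follows.

(ii) The Monster is perfect with trivial Schur multiplier \cite{At}. By the K\"unneth formula, the anomaly is therefore determined by its restrictions to the two factors. On $\BM$ it is an $|X|$-th power, hence trivial. On $\Sym(X)$ it is trivial because permutations of a holomorphic VOA of central charge divisible by $24$ have no anomaly \cite{EG}.

(iii) By \cite{DLM2}, the character of $V^\natural(g)$ is a multiple of $T_g(-1/\tau)$, where $T_g$ is the McKay--Thompson series determined in \cite{Bo}. For $g\ne1$ its lowest weight is thus either at least $1$, or equal to $1-1/n$ with $n\ge2$ (cf.\ \cite{Tu}). This settles the case $\sigma=1$. In general, by \cite{BDM}, $H_X(k)$ is a tensor product over the cycles of $\sigma$. A cycle of length $l$ contributes $l-1/l+h/l$ to the lowest weight, where $h\ge0$ is the lowest weight of $V^\natural(g^l)$.
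\end{proof}

\subsection{The categories $\Rep(D^\w(G,A))$}
An object of $\Rep(D^\w(G))$ is a $G$-graded space with a compatible projective $G$-action, and $\Rep(G)$ consists of the objects concentrated in degree $1$. By \cite[Theorem 5.5]{MN1}, the category $\BB=\Rep(D^\w(G,A))$ is the centralizer of a pointed subcategory $\AA$, which has one simple object $\widehat a$ in each degree $a\in A$. A representation of $G$ centralizes $\widehat a$ exactly when $a$ acts trivially on it. Hence $\Rep(\ol G)\subseteq\BB$, where $\ol G=G/A$.

\begin{lem}\label{l:B}
If $\BB$ is modular, the category $\PP$ of local $\BC^{\ol G}$-modules in $\BB$ is pointed with $|A|$ simple objects, and $\ol G$ fixes each of them.
\end{lem}
\begin{proof}
We have $\Rep(D^\w(G))=\AA\boxtimes\BB$. Passing to local $\BC^{\ol G}$-modules gives $\Rep(D^{\w|_A}(A))=\AA\boxtimes\PP$. This category has dimension $|A|^2$ and contains the $|A|^2$ invertible objects $\widehat a\otimes\chi$, where $\chi$ is a character of $A$. The group $\ol G$ fixes $\widehat a$ because it comes from $\Rep(D^\w(G))$, and fixes $\chi$ because $A$ is central.
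\end{proof}

\section{Two constructions of finite groups}

\subsection{Trivializing a cocycle with a perfect kernel}

\begin{lem}\label{l:kill}
For any finite group $G$ and $[\w]\in H^3(G,\BC^\times)$ there is a finite group $E$ and a surjection $E\to G$, with \emph{perfect} kernel, such that $[\w]$ inflates to the trivial class on $E$.
\end{lem}
\begin{proof}
We may use coefficients $\BQ/\BZ$. Let $\Phi$ be a finitely generated virtually free group. Then $\Phi$ is good in the sense of \cite[I, \S2.6]{Se}, so $H^3(\Phi,\BZ/n)$ is the direct limit of the corresponding groups for the finite quotients of $\Phi$. Since $\Phi$ is of type $FP_\infty$, the same holds for $\BQ/\BZ$. We deduce:

\smallskip\noindent
$(*)$ If $\Phi\to G$ is onto and $[\w]$ becomes trivial on $\Phi$, then $[\w]$ becomes trivial on some finite quotient of $\Phi$ through which the map factors.

\smallskip
Applying $(*)$ to a free group gives a finite group $E_0$ mapping onto $G$ on which $[\w]$ is trivial. Let $C_1,\dots,C_r$ be the cyclic subgroups of the kernel, and embed each $C_i$ in a finite perfect group $B_i$. Let $\Phi$ be obtained from $E_0$ by amalgamating $B_i$ along $C_i$ for every $i$. It is the fundamental group of a finite tree of finite groups, hence virtually free.

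Extend $E_0\to G$ to $\Phi$ by sending each $B_i$ to $1$. The kernel is the normal closure of the $B_i$, so it is perfect. As $H^2(C_i,\BQ/\BZ)=0$, the Mayer--Vietoris sequence shows that restriction
$$
H^3(\Phi,\BQ/\BZ)\longrightarrow H^3(E_0,\BQ/\BZ)\oplus\bigoplus_iH^3(B_i,\BQ/\BZ)
$$
is injective. So $[\w]$ is trivial on $\Phi$. Now apply $(*)$ again, noting that a quotient of a perfect group is perfect.
\end{proof}

\subsection{Permutation groups attached to graphs}
Fix an integer $m\ge3$ and put
$$
d=d(m)=|\BM|\,(2^m-1)^2 .
$$

\begin{prop}\label{p:perm}
Let $G$ and $\w$ be given. For every sufficiently large multiple $n$ of $d$ there are a set $X$ of size $n$ and groups $P\trianglelefteq Q\subseteq\Sym(X)$ with $Q/P\cong G$, such that:
\begin{enumerate}
\item[\rm(a)] $P$ is perfect, $Q=N_{\Sym(X)}(P)$, and $[\w]$ inflates to the trivial class on $Q$;
\item[\rm(b)] each nonidentity element of $Q$ acts nontrivially on at least three $Q$-orbits;
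\item[\rm(c)] a permutation of $X$ lies in $P$ if, on each union of two $P$-orbits, it agrees with some element of $P$;
\item[\rm(d)] $G$ permutes the $P$-orbits faithfully, and each has more than $m$ points.
\end{enumerate}
\end{prop}
\begin{proof}
Take $E\to G$ from Lemma \ref{l:kill}, with kernel $E_1$. Multiplying both $E$ and $E_1$ by a large alternating group, we may assume that $d$ divides $|E|$.

\medskip
Step (I). \emph{A coloured graph.} Let $t=|E|+3$. Choose $a_{ij}\in E$ for $1\le i<j\le t$ so that all $a_{1j}=1$ and the $a_{2j}$ exhaust $E$. Let $\Gamma_1$ have vertices $(x,i)\in E\times\{1,\dots,t\}$ and edges $\{(x,i),(xa_{ij},j)\}$ for $i<j$. Give $(x,i)$ the colour $m+i$. The paths
$$
(x,1),\ (x,2),\ (xa_{2j},j),\ (xa_{2j},1)
$$
show that $\Gamma_1$ is connected. Each vertex has exactly one neighbour of each other colour, so a colour-preserving automorphism that fixes a vertex is trivial. The colour-preserving automorphisms are therefore the left translations by $E$, and they act freely on edges.

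Next, subdivide the six edges of a tetrahedron into paths of lengths $1,2,3,4,5,l$, where $l\ge6$, and join one new vertex to all the others. The resulting graph $\Gamma_2$ has $2l+28$ edges. It has no nontrivial automorphism, since an automorphism fixes the new vertex and then preserves each of the six paths. Give all its vertices the colour $m$.

The disjoint union $\Gamma=\Gamma_1\sqcup\Gamma_2$ has colour-preserving automorphism group $E$, and every vertex has degree at least $3$.

\medskip
Step (II). \emph{The groups.} For a vertex $v$ of colour $r$, let $S_v=GL_r(2)$ act on the set $\Omega_v$ of nonzero vectors of $\mathbb F_2^r$. This is a nonabelian simple group, and it is its own normalizer in $\Sym(\Omega_v)$. Indeed, the normalizer preserves the smaller of the two orbits on $3$-subsets, namely the set of projective lines. Put
$$
X=\coprod_{e=\{u,v\}}X_e,\qquad X_e=\Omega_u\times\Omega_v,\qquad P_0=\prod_vS_v,
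$$
where $e$ runs over the edges of $\Gamma$. Both $P_0$ and $E$ act on $X$, and we set
$$
P=P_0\rtimes E_1,\qquad Q=P_0\rtimes E .
$$
The orbits of $P$ and of $Q$ correspond to the orbits of $E_1$ and of $E$ on edges. Property (d) follows, since $E$ acts freely on the edges of $\Gamma_1$.

The graph $\Gamma_1$ contributes a multiple of $|E|$ to $|X|$, and $\Gamma_2$ contributes $(2^m-1)^2(2l+28)$. So $|X|$ can be made equal to any large multiple of $d$.

\medskip
Step (III). \emph{Proof of} (a). Only the normalizer needs discussion. As $C_P(P_0)=1$, the group $P_0$ is the socle of $P$. It is therefore enough to show that any $y\in\Sym(X)$ normalizing $P_0$ lies in $Q$.

Such a $y$ permutes the simple factors $S_v$, preserving colours, and it permutes the $P_0$-orbits $X_e$. Since $S_v$ acts nontrivially on $X_e$ exactly when $v\in e$, it induces an automorphism of $\Gamma$. After multiplying by an element of $E$, we may assume that $y$ normalizes each $S_v$.

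Then $y$ preserves each $X_e$ and its two partitions into $S_u$-orbits and $S_v$-orbits. So it acts on $X_e$ by a pair $(y_{u,e},y_{v,e})$. Each $y_{v,e}$ normalizes $S_v$, hence belongs to it. It induces the same automorphism of $S_v$ as $y$ does, so it is independent of $e$. Thus $y\in P_0$.

\medskip
Step (IV). \emph{Proof of} (b) \emph{and} (c). An element of $Q$ outside $P_0$ moves every edge of $\Gamma_1$, and these edges form $\binom t2\ge3$ orbits under $E$. An element of $P_0$ with nontrivial component at $v$ acts nontrivially on $X_e$ for every edge $e$ at $v$. There are at least three such edges, and they lie in distinct $E$-orbits. This proves (b).

Let $y$ be as in (c). Multiplying by an element of $P$, we may assume that $y$ is trivial on one $P$-orbit $o$ belonging to $\Gamma_1$. An element of $P$ which is trivial on $o$ lies in $P_0$. Pairing $o$ with each other orbit, we see that $y$ acts on every $X_e$ by a pair $(y_{u,e},y_{v,e})\in S_u\times S_v$.

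Now let $e,e'$ be edges at $v$, and let $p\in P$ agree with $y$ on $X_e\cup X_{e'}$. We may take $p\in P_0$, because $E$ acts freely on the edges of $\Gamma_1$ and trivially on the part of $X$ belonging to $\Gamma_2$. Hence $y_{v,e}=y_{v,e'}$, and $y\in P_0$.
\end{proof}

\section{The holomorphic case}

We prove the case $A=1$ along an arithmetic progression of central charges, with some extra information for later use.

\begin{thm}\label{t:hol}
Let $G$, $\w$ and $m\ge3$ be given. For every sufficiently large multiple $c$ of $24\,d(m)$ there is a holomorphic VOA $V$ of central charge $c$ with $\Aut(V)=G$, such that:
\begin{enumerate}
\item[\rm(i)] $V^G$ is positive, and $V^G\Mod\simeq\Rep(D^\w(G))$ by an equivalence under which $V$ is the algebra $\BC^G$;
\item[\rm(ii)] $V_1=0$, and $V_2$ has a basis of orthogonal Virasoro vectors of central charge greater than $m$, which $G$ permutes faithfully;
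\item[\rm(iii)] for $g\ne1$, all weights of $V(g)$ exceed $2$;
\item[\rm(iv)] $\Aut(V^{G_1})=G/G_1$ for every normal subgroup $G_1$ of $G$.
\end{enumerate}
\end{thm}

\subsection{Construction of $V$}
Take $X,P,Q$ from Proposition \ref{p:perm} with $|X|=c/24$, and set
$$
H=H_X,\qquad K=\BM\times P,\qquad N=\BM\times Q .
$$
Then $K$ is perfect and is the kernel of a surjection $\pi:N\to G$. By Lemma \ref{l:moon}(i), $N$ is the normalizer of $K$ in $\Aut(H)$. By Lemma \ref{l:moon}(iii) and Proposition \ref{p:perm}(b),
\begin{equation}\label{e:gap}
\text{all weights of $H(x)$ exceed $2$ when $1\ne x\in N$.}
\end{equation}
In particular $H^N$ and $H^K$ are positive. The anomaly of $N$ and the class of $\pi^*\w$ are both trivial, so we may identify
$$
H^N\Mod=\Rep(D^{\pi^*\w}(N)).
$$

The structure constants of this category depend only on images in $G$, and they equal $1$ whenever an argument lies in $K$. So the group algebra $\BC K$, with its natural grading and the conjugation action of $N$, is a connected \'etale algebra. For an object $Z$ of $\Rep(D^\w(G))$ put
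$$
\widetilde Z=\bigoplus_{x\in N}Z_{\pi(x)} .
$$
Here $N$ acts on vectors through $\pi$ and on degrees by conjugation, and $\BC K$ acts by shifting degrees. Then $\widetilde Z$ is a local $\BC K$-module, and $Z\mapsto\widetilde Z$ is a fully faithful braided tensor functor. It is an equivalence onto the category of local modules, since both have dimension $|N|^2/|K|^2$. (This is a special case of results in \cite{DS} and \cite{EG}.)

Let $T$ be the extension of $H^N$ given by $\BC K$, so that $T\Mod\simeq\Rep(D^\w(G))$. Let $V$ be the extension of $T$ given by $\BC^G$. Then $V$ is holomorphic and $G$ acts faithfully on it with $V^G=T$. This gives (i). If $Z$ is a simple object outside $\Rep(G)$, then $\widetilde Z$ has no component of degree $1$. So (iii) follows from \eqref{e:gap}.

As an algebra in $H^N\Mod$ we have
\begin{equation}\label{e:V}
V=\BC^G\otimes\BC K=H^K\oplus V' ,
\end{equation}
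where $H^K=\BC^{N/K}$ is the component of degree $1$, and $V'$ is the sum of the other components. The group $G$ acts on $H^K$ as $N/K$. The space $V'$ is an $H^K$-module which has no simple $H^N$-summand in common with $H$. By Theorem \ref{t:orb}(iv),
\begin{equation}\label{e:tw}
\text{each simple $H^K$-summand of $V'$ lies in $H(k)$ for some $1\ne k\in K$.}
\end{equation}
Hence $V$ and $H^K$ agree in weights at most $2$. For a $P$-orbit $o$, let $\ee_o$ be the conformal vector of the tensor factor $H_o$ of $H$. Its central charge is $24|o|$. We have $V_1=0$, and the $\ee_o$ form a basis of $V_2$. Now (ii) follows from Proposition \ref{p:perm}(d).

\subsection{Automorphisms of $V$}
Let $\phi\in\Aut(V)$. The $\ee_o/2$ are the primitive idempotents of $V_2$, so $\phi$ permutes them. Write $L_o$ for the weight operator of $\ee_o$. For an $H^K$-module $M$ and a union $I$ of $P$-orbits, put
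$$
M[I]=\{v\in M\mid L_ov=0\text{ for all orbits }o\not\subseteq I\}.
$$
Thus $H[I]=H_I$.

\medskip
Step (I). \emph{If $I$ is a union of at most two orbits and $1\ne k\in K$, then $H(k)[I]=0$.}

We have $H(k)=\bigotimes_oH_o(k)$. By Proposition \ref{p:perm}(b), $k$ acts nontrivially on at least three of the $H_o$. (An element of $\BM$ other than $1$ does so on all of them.) One of these orbits is not contained in $I$, and the eigenvalues of its operator $L_o$ are positive by Lemma \ref{l:moon}(iii).

\medskip
Step (II). \emph{$\phi$ preserves $H^K$.}

Let $B$ be the subVOA generated by the spaces $V[I]$, where $I$ runs over the unions of at most two orbits. It is $\phi$-invariant. By \eqref{e:tw} and Step (I), $V[I]=(H_I)^K$ for these $I$, so $B\subseteq H^K$.

Let $K_o$ be the image of $K$ in $\Aut(H_o)$. Then $B$ contains $\bigotimes_o(H_o)^{K_o}$. By Theorem \ref{t:orb}(ii), $B=H^{K^*}$ for a group $K^*$ with $K\subseteq K^*\subseteq\prod_oK_o$. An element $y\in K^*$ fixes $(H_I)^K$ pointwise, so it agrees on $H_I$ with an element of $K$. Hence the components of $y$ in $\BM$ are the same on all orbits, and its permutation part lies in $P$ by Proposition \ref{p:perm}(c). Therefore $K^*=K$ and $B=H^K$.

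\medskip
Step (III). \emph{$\phi$ acts on $H^K$ as an element of $G$.}

Consider the simple $H^K$-modules $M$ with $M[o]\ne0$ for some orbit $o$. They are permuted by $\phi$, and they lie in $\Rep(K)$ by Step (I). They include the modules attached to all irreducible representations of $K$ that occur in some $H_o$. These representations are jointly faithful, so they generate $\Rep(K)$. By Lemma \ref{l:lift}, the restriction of $\phi$ to $H^K$ is induced by an element of the normalizer $N$.

\medskip
Step (IV). \emph{If $\phi$ is trivial on $H^K$, then $\phi=1$.}

In this case $\phi$ is an automorphism of the algebra \eqref{e:V} that preserves the grading and fixes $\BC^G$. So $\phi(1\otimes k)=\lambda_k\otimes k$, where $k\mapsto\lambda_k$ is a homomorphism from $K$ to the abelian group of units of $\BC^G$. It is trivial because $K$ is perfect.

\medskip
Steps (III) and (IV) show that $\Aut(V)=G$. It remains to prove (iv). By (iii), the simple $V^{G_1}$-modules of lowest weight at most $2$ lie in $\Rep(G_1)$. They generate it, because $G_1$ is faithful on $V_2$. Every automorphism of $V^{G_1}$ permutes these modules, so it extends to $V$ by Lemma \ref{l:lift}. This completes the proof of Theorem \ref{t:hol}. \qed

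\section{The general case}

One could realize $D^\w(G,A)$ by gluing $V^G$ to a lattice VOA along $\AA$. That is a simple current extension, however, and the characters of $A$ would act as unwanted automorphisms. We first replace the lattice VOA by an orbifold with no simple currents.

\subsection{A lattice orbifold without simple currents}
For $n\ge5$, let $S(n)\subseteq SL_n(\BC)$ be generated by the even permutation matrices and the group $D$ of diagonal matrices of determinant $1$ whose entries are $n$-th roots of unity. It contains the center of $SL_n(\BC)$. It is irreducible on $\BC^n$, since it permutes the coordinate lines transitively and $D$ acts on them by distinct characters. It is also perfect: in additive notation $D$ is spanned by the vectors $\epsilon_j-\epsilon_i=\sigma(\epsilon_i-\epsilon_l)-(\epsilon_i-\epsilon_l)$, where $\sigma=(i\,j\,k)$ and $i,j,k,l$ are distinct.

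Let $\Lambda$ be an orthogonal sum of root lattices $\mathsf A_{n_i-1}$ with all $n_i\ge5$, and let $W=V_\Lambda$ be its lattice VOA. The group $S=\prod_iS(n_i)$ acts on every $W$-module, by exponentiating the Lie algebra $W_1=\bigoplus_i\mathfrak{sl}_{n_i}$. Its center acts on $V_{\Lambda+\lambda}$ by the character corresponding to $\lambda\in\Lambda^*/\Lambda$. Put
$$
\ol S=S/Z(S)\subseteq\Aut(W),\qquad R=W^{\ol S}=\bigotimes_iR(n_i),
$$
where $R(n)$ denotes the fixed points of $S(n)$ on $V_{\mathsf A_{n-1}}$.

\begin{prop}\label{p:R}
\begin{enumerate}
\item[\rm(i)] The centralizer of $\ol S$ in $\Aut(W)$ is trivial.
\item[\rm(ii)] $R$ is positive and $R_1=0$.
\item[\rm(iii)] $R$ is the only invertible $R$-module.
\end{enumerate}
\end{prop}
\begin{proof}
(i) $W$ is generated by $W_1$, and an automorphism centralizing $\ol S$ preserves each simple ideal of $W_1$. So we may assume there is one factor. The automorphism lifts to an automorphism $\beta$ of $SL_n(\BC)$ with $\beta(s)=\chi(s)s$ for $s\in S$, where $\chi$ is a character of $S$. As $S$ is perfect, $\chi=1$. Then $\beta$ fixes the center, so it is inner, and it is trivial by Schur's lemma.

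(ii) We have $R_1=0$ by irreducibility. Each element of $\ol S$ is conjugate to $e^{2\pi ih_0}$ for some $h\in\BQ\otimes\Lambda$. Its simple twisted modules are the spaces $V_{\Lambda+\mu}$, with $\mu$ in a coset of $\Lambda^*$ in $\BQ\otimes\Lambda$. Their weights are positive unless $\mu\in\Lambda$, in which case the module is $W$. Now use Theorem \ref{t:orb}(iii).

(iii) By Theorem \ref{t:orb}(iii), an invertible $R$-module corresponds to a simple $g$-twisted $W$-module with a compatible linear action of $\ol S$. Then $g$ is central in $\ol S$, so $g=1$ by (i), and the module is some $V_{\Lambda+\lambda}$. By Schur's lemma the given action differs from the natural action of $S$ by a character, which must be trivial. Hence $Z(S)$ acts trivially. So the module is $W$ with its natural action, and this is the unit object.
\end{proof}

\begin{lem}\label{l:lattice}
Every nondegenerate quadratic form $q$ on a finite abelian group is the discriminant form of an even lattice containing such a $\Lambda$ with finite index.
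\end{lem}
\begin{proof}
There is a nonzero positive definite even lattice with discriminant form $-q$ \cite{Ni}. It has a sublattice of finite index with an orthogonal basis, say of norms $2r_i$. So $q$ is the form induced on $J^\perp/J$ for an isotropic subgroup $J$ of $\bigoplus_i(\BZ/2r_i,\,-y^2/4r_i)$.

The lattice $\mathsf A_{8r-1}$ has discriminant form $x/2-x^2/16r$ on $\BZ/8r$. The element $4r$ is isotropic, and its orthogonal complement consists of the elements $x=2y$. The corresponding even overlattice therefore has discriminant form $(\BZ/2r,\,-y^2/4r)$. Take the sum of these overlattices for the various $r_i$, and pass to the overlattice defined by $J$.
\end{proof}

Suppose that $B$ is a VOA of CFT type with $B_1=0$. Call a Virasoro vector $\ee$ \emph{isolated} if $\ee\cdot B_2=\BC\ee$. Distinct isolated vectors are orthogonal, so there are only finitely many. If the algebra $B_2$ is a direct sum of ideals, then each isolated vector lies in one of them.

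\subsection{Proof of the Main Theorem}
Let $\BB=\Rep(D^\w(G,A))$, and let $\PP$ be as in Lemma \ref{l:B}. By Lemma \ref{l:lattice} there is a lattice $L_0\supseteq\bigoplus_i\mathsf A_{n_i-1}$ with $V_{L_0}\Mod\simeq\PP$. Choose $m\ge3$ larger than the absolute value of the central charge of every isolated vector of the $R(n_i)$ and of $R(9)$. Put $d=d(m)$.

The categories $\BB$ and $\PP$ have the same multiplicative central charge. So by Milgram's formula, an admissible $c$ is congruent to $\rank L_0$ modulo $8$. Choose $j$ with $0\le j<3d$ so that the lattice $L=L_0\oplus E_8^{\oplus j}$ satisfies $24d\mid c-\rank L$. Since $E_8\supseteq\mathsf A_8$, the lattice $L$ contains a root lattice $\Lambda$ of the kind considered above. Let $W,S,\ol S,R$ be attached to $\Lambda$, and write $\RR=R\Mod$.

\medskip
Step (I). \emph{The category $\MM=\RR^{\rev}\boxtimes\BB$ is that of a twisted double.}

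Let $S_L$ be the image of $S$ in $\Aut(V_L)$. The fixed points of $Z(S)$ on $V_L$ are $W$, so $R=V_L^{S_L}$. Moreover $S_L$ fixes every simple $V_L$-module up to isomorphism, because $S$ acts on each of them.

Thus $\MM$ contains $\Rep(S_L\times\ol G)$. The centralizer of this subcategory is an equivariantization of $\PP^{\rev}\boxtimes\PP$, for an action that fixes all simple objects. The diagonal subcategory of $\PP^{\rev}\boxtimes\PP$ is therefore stable, and it has trivial twist. Its equivariantization is a Tannakian subcategory $\Rep(F)$ of $\MM$, of dimension $|S_L||\ol G||A|=(\dim\MM)^{1/2}$. A modular category with such a Lagrangian subcategory is a twisted double \cite[\S4]{DGNO}. That is, $\MM\simeq\Rep(D^\mu(F))$ for some $\mu$, compatibly with $\Rep(F)$.

The inclusion $\Rep(\ol G)\subseteq\Rep(F)$ gives a normal subgroup $F_1$ with $F/F_1\cong\ol G$.

\medskip
Step (II). \emph{Construction of $U$.}

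Only finitely many $j$ occur, hence only finitely many pairs $(F,\mu)$. So for all large admissible $c$, Theorem \ref{t:hol} gives a holomorphic VOA $V$ of central charge $c-\rank L$ with $\Aut(V)=F$ and $V^F\Mod\simeq\MM$. Then
$$
(R\otimes V^F)\Mod\simeq\RR\boxtimes\RR^{\rev}\boxtimes\BB .
$$
Let $T$ be the extension of $R\otimes V^F$ by the canonical Lagrangian algebra $\bigoplus_ZZ^*\boxtimes Z$ of $\RR\boxtimes\RR^{\rev}$, where $Z$ runs over the simple objects of $\RR$ \cite{DMNO}. Then $T\Mod\simeq\BB$. Let $U$ be the extension of $T$ by $\BC^{\ol G}$. It has central charge $c$ and module category $\PP$, and $\ol G$ acts faithfully on it with $U^{\ol G}=T$.

Put $Y=V^{F_1}$. As an $R\otimes Y$-module,
\begin{equation}\label{e:U}
U=\bigoplus_ZZ^*\otimes Y_Z ,
\end{equation}
where the $Y_Z=Z\boxtimes\BC^{\ol G}$ are pairwise inequivalent simple $Y$-modules. The group $\ol G$ acts on $Y$ as $F/F_1$. It remains to show that $U_1=0$ and that any $\phi\in\Aut(U)$ lies in $\ol G$.

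\medskip
Step (III). \emph{We have $U_1=0$, and we may assume that $\phi$ preserves $R$ and is trivial on $Y$.}

Suppose that $Z$ is not the unit object. Then $Z^*$ has positive weights. Also $Y_Z$ has no summand isomorphic to $V^F$, so its weights are at least $2$ by Theorem \ref{t:hol}(ii) and (iii). Thus $U$ agrees with $R\otimes Y$ in weights at most $2$. This gives $U_1=0$ and a decomposition into ideals $U_2=R_2\oplus Y_2$.

The algebra $R_2$ is the direct sum of the weight $2$ spaces of the tensor factors of $R$. The algebra $Y_2$ has a basis of orthogonal Virasoro vectors of central charge greater than $m$, namely the $F_1$-orbit sums of the basis of $V_2$. By the choice of $m$, the conformal vector of $Y$ is the sum of all isolated vectors of $U$ whose central charge has absolute value greater than $m$.

So $\phi$ fixes the conformal vectors of $Y$ and of $R$. It therefore preserves the kernels of their weight operators, which are $R$ and $Y$. By Theorem \ref{t:hol}(iv), $\Aut(Y)=F/F_1$. After multiplying by an element of $\ol G$, then, $\phi$ is trivial on $Y$.

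\medskip
Step (IV). \emph{$\phi$ is trivial on $R$.}

The summands in \eqref{e:U} are the isotypic components for $Y$, so $\phi$ preserves each of them. Hence $\phi|_R$ fixes every simple $R$-module up to isomorphism. By Lemma \ref{l:lift} it extends to an automorphism $\psi$ of $W$ normalizing $\ol S$.

Let $\widetilde Y$ be the extension of $Y$ given by the algebra $\BC^{\ol S}$ in $\Rep(\ol S)\subseteq\RR^{\rev}$. Then $R\otimes Y=(W\otimes\widetilde Y)^{\ol S\times\ol S}$. The terms of \eqref{e:U} with $Z\in\Rep(\ol S)$ form a $\phi$-invariant subVOA $U'$. As an algebra it is the canonical algebra of $\Rep(\ol S)$, that is, the algebra of functions on $(\ol S\times\ol S)/\Delta$, where $\Delta$ is the diagonal. So we may identify $U'$ with $(W\otimes\widetilde Y)^\Delta$.

Now $(\psi\otimes1)\circ\phi^{-1}$ fixes $R\otimes Y$ pointwise, and it maps $U'$ isomorphically onto $(W\otimes\widetilde Y)^{\Delta'}$, where
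$$
\Delta'=\{(\psi s\psi^{-1},s)\mid s\in\ol S\}.
$$
Therefore $\Delta'$ is conjugate to $\Delta$ in $\ol S\times\ol S$, which means that $\psi$ induces an inner automorphism of $\ol S$. By Proposition \ref{p:R}(i) we get $\psi\in\ol S$, and so $\phi|_R=1$.

\medskip
Step (V). \emph{$\phi=1$.}

By Schur's lemma, $\phi$ acts on $Z^*\otimes Y_Z$ by a scalar $\lambda_Z$. In the canonical algebra, the product of the summands indexed by $Z$ and $Z'$ has a nonzero component in the summand indexed by $Z''$ whenever $Z''$ occurs in $Z\otimes Z'$. For all such triples, then, $\lambda_{Z''}=\lambda_Z\lambda_{Z'}$. Thus $\lambda$ is a character of the universal grading group of $\RR$. For a modular category this group is dual to the group of invertible objects \cite{GN}, so it is trivial by Proposition \ref{p:R}(iii).

\medskip
Hence $\Aut(U)=\ol G$, and the Main Theorem is proved. \qed

\section{Some consequences}

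\subsection{Groups with one involution}
Suppose that $G$ has a unique subgroup $A$ of order $2$. By the Main Theorem of \cite{MN2}, $D^\w(G,A)$ is modular exactly when $\langle[\w]\rangle$ contains the $2$-part of $H^3(G,\BC^\times)$.

\begin{cor}
For each such $\w$ there are infinitely many strongly rational VOAs $U$ with two simple modules such that $\Aut(U)\cong G/A$ and $U^{\Aut(U)}\Mod\simeq\Rep(D^\w(G,A))$. In particular, for every odd prime power $q$, the group $PSL_2(q)$ is the full automorphism group of a VOA realizing $D^\w(SL_2(q),A)$. \qed
\end{cor}

\subsection{VOAs without automorphisms}
Any two positive definite even unimodular lattices of the same rank are joined by a chain of neighbours \cite{Kn}. The corresponding operation on holomorphic VOAs is the cyclic orbifold construction. It replaces $V$ by a $\BZ/n$-graded simple current extension of $V^{\langle g\rangle}$, where $g$ has order $n>1$. In central charge $24$ it produces every known holomorphic VOA from the Leech lattice VOA (\cite{FLM}, \cite{MS}). Nothing of the kind holds in general.

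\begin{cor}\label{c:rigid}
For every sufficiently large multiple $c$ of $8$ there is a holomorphic VOA $V$ of central charge $c$ with $\Aut(V)=1$. It is not a simple current extension of any proper subVOA, and it is neither the source nor the result of a cyclic orbifold construction.
\end{cor}
\begin{proof}
Take $G=1$ in the Main Theorem. A nontrivial grading by an abelian group gives a nontrivial automorphism, and the remaining statements follow.
\end{proof}

\subsection{The super-modular case}
Suppose that $|A|=2$ and that $D^\w(G,A)$ is super-modular. By \cite[\S4.2]{MN2}, the nontrivial simple object $\widehat a$ of $\AA$ is then a fermion. If $T=T_{\bar0}\oplus T_{\bar1}$ is a simple vertex operator superalgebra with $T_{\bar0}$ strongly rational, we call the centralizer of $T_{\bar1}$ in $T_{\bar0}\Mod$ its \emph{Neveu--Schwarz category}.

\begin{thm}
There is a vertex operator superalgebra $U$, with parity involution $\sigma$, such that $\Aut(U)=\langle\sigma\rangle\times\ol G$ and the Neveu--Schwarz category of $U^{\ol G}$ is $\Rep(D^\w(G,A))$.
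\end{thm}
\begin{proof}
Take $V$ from Theorem \ref{t:hol}. By \cite{CKM}, the sum $T=V^G\oplus\widehat a$ is a vertex operator superalgebra. Its Neveu--Schwarz category is the centralizer of $\AA$, as required. Since $\Rep(\ol G)$ centralizes $\widehat a$, we can extend $T$ by $\BC^{\ol G}$ to a superalgebra $U$ with $U^{\ol G}=T$.

The even part of $U$ is $V^A$, and $\Aut(V^A)=\ol G$ by Theorem \ref{t:hol}(iv). The odd part is an invertible $V^A$-module. So an automorphism that is trivial on $V^A$ acts on the odd part by $\pm1$.
\end{proof}

\end{document}
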